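\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Kb}{\overline K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Sel}{\mathrm{Sel}}
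\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Galois sections and Fontaine--Laffaille modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Selmer sections of a proper hyperbolic polycurve, of any dimension and over any number field $K$, give only finitely many $K_v$-points at each finite place $v$. For curves over fields with no CM subfield this is due to Betts and Stix. We also show that a Selmer section of a curve is determined by its image in the geometrically pro-$p$ fundamental group, for any one prime $p$. This makes localisation at a single place injective for a class of curves. As an application, every Selmer section of the Fermat curve of degree $n$ over $K$ comes from a rational point, provided that $4\mid n$, that $n>6[K:\Q]$, that $2$ is totally ramified in $K$, and that the narrow class number of $K$ is odd.
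\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field and $X/K$ a smooth, projective, geometrically connected variety. The \'etale fundamental group of $X$ is an extension
\begin{equation}\label{eq:fes}
1\to\Delta_X\to\pi_1(X)\to G_K\to1,\qquad \Delta_X=\pi_1(X_{\Kb}).
\end{equation}
Rational points split this sequence. For a curve of genus at least $2$, Grothendieck's Section Conjecture asserts that there are no other splittings, up to conjugation by $\Delta_X$. We study the splittings which come from points locally.

\begin{defi}
A section $s$ of \eqref{eq:fes} is \emph{Selmer} if, for every place $u$, its restriction to the decomposition group $G_u$ arises from a point of $X(K_u)$. Let $\Sec^\Sel(X/K)$ be the set of conjugacy classes of Selmer sections. For a finite place $v$, let $X(K_v)^\Sel$ be the set of points which give rise to $s|_{G_v}$ for some Selmer section $s$.

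For a curve $Y$ of genus $\geq2$ the point attached to $s$ is unique. We denote it by $y_v(s)$, so that $Y(K_v)^\Sel$ is the image of the \emph{localisation map} $\loc_v\colon s\mapsto y_v(s)$.
\end{defi}

Betts and Stix \cite[Theorem~A]{BS} proved that $Y(K_v)^\Sel$ is finite when $K$ contains no CM subfield. We improve their theorem in two directions. The first removes both the hypothesis on $K$ and the restriction to dimension one. A \emph{proper hyperbolic polycurve} is a variety admitting a tower $X=X_d\to\dots\to X_0=\Spec K$ of smooth proper families of geometrically connected curves of genus $\geq2$. Kodaira fibrations are examples.

\begin{thmABC}\label{thm:A}
Let $X$ be a proper hyperbolic polycurve over a number field $K$. Then $X(K_v)^\Sel$ is finite for every finite place $v$ of $K$.
\end{thmABC}

The second direction concerns the fibres of $\loc_v$. For a prime $p$, let $\pi_1^{(p)}(Y)$ be the quotient of $\pi_1(Y)$ in which $\Delta_Y$ is replaced by its maximal pro-$p$ quotient $\Delta_Y^{(p)}$.

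\begin{thmABC}\label{thm:B}
Let $Y$ be a smooth projective curve of genus $\geq2$ over a number field $K$, and let $p$ be any prime. Two Selmer sections of $Y$ which become conjugate in $\pi_1^{(p)}(Y)$ are conjugate.
\end{thmABC}

So the pro-$p$ part of a Selmer section determines its local points at all places, including those not above $p$. When the relevant pro-$p$ Galois group is small, one place is enough to determine the section.

\begin{thmABC}\label{thm:C}
Let $Y$, $K$ and $p$ be as above. Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those of bad reduction for $Y$, and let $v$ be a finite place. Suppose that
\begin{enumerate}
\item[(i)] $G_K$ acts on $H^1(Y_{\Kb},\F_p)$ through a $p$-group, and
\item[(ii)] $v$ splits in no cyclic extension of $K$ of degree $p$ unramified outside $\Sigma$.
\end{enumerate}
Then $\loc_v$ is injective, and $\Sec^\Sel(Y/K)$ is finite.
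\end{thmABC}

No condition is imposed on the rank of the Jacobian, and both hypotheses pass to Galois $p$-extensions of $K$ unramified outside $\Sigma$. The theorem applies with $p=2$ to $y^2=x^5+qx$ over $\Q$, for each prime $q\equiv\pm3\pmod8$. It also applies to the Fermat curve of regular prime degree $p\geq5$ over each field $\Q(\mu_{p^m})$, $m\geq1$. For many Fermat curves we can determine the sections completely.

\begin{thmABC}\label{thm:D}
Let $K$ be a number field of odd narrow class number in which $2$ is totally ramified. If $4\mid n$ and $n>6[K:\Q]$, then every Selmer section of the curve $x^n+y^n=z^n$ over $K$ arises from a $K$-point with $xyz=0$.
\end{thmABC}

The $p$-adic section conjecture has recently been announced in \cite{OAI}. Together with the real section conjecture, it implies that every section of a curve of genus $\geq2$ is Selmer. Granting this, Theorem~\ref{thm:D} is the full Section Conjecture for these curves. We do not use \cite{OAI}.

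\begin{rmk}
The Section Conjecture over $\Q$ for Fermat curves is due to Zhou \cite{Zh}, following Steklov \cite{Ste}. Their proofs use modularity and Stoll's results on curves mapping to abelian varieties of rank zero \cite{Sto}. Betts, Kumpitsch and L\"udtke \cite{BKL} obtain the conjecture for Selmer sections from Kim's conjecture at almost all primes. Porowski \cite{Po1,Po2} shows that a section is determined by its localisations at suitable infinite sets of places. Theorem~\ref{thm:C} uses a single place. For the role of regular primes in constructing non-geometric pro-$p$ sections, see Hoshi \cite{Ho}.
\end{rmk}

\begin{rmk}
One would like to know that $\loc_v$ is injective for every curve and every finite place. We do not prove this, nor do we prove that $\Sec^\Sel(Y/K)$ is finite for every curve. Theorem~\ref{thm:B} reduces both questions to the pro-$p$ fundamental group for a single prime, which may be chosen freely.
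\end{rmk}

\subsection{Method of proof}

Like \cite{BS}, we follow Lawrence and Venkatesh \cite{LV} and attach Galois representations to sections by means of a Kodaira--Parshin family. The CM hypothesis in \cite{BS} is there to control subrepresentations. We choose representations which have none.

\subsubsection{Twisting}
We take a cyclic cover of a curve $C$, branched along a moving divisor, and twist its cohomology by a character $\chi$ of $p$-power order of the geometric fundamental group of $C$. A section $s$ then gives a compatible system $V_\chi(s)$. Twisting by a generic character of finite order is an idea of Lawrence and Sawin \cite{LS}.

\subsubsection{Varying the character}
At an auxiliary prime $\ell$, the Fontaine--Laffaille modules of all the $V_\chi(s)$ are fibres of a single algebraic object on the Jacobian of $C$ modulo $\ell$. This object relates the pullbacks of two Picard bundles under Frobenius and under multiplication by $\ell$. These operations multiply degrees by $\ell$ and by $\ell^2$, and the discrepancy makes the object rigid. We use the theta divisors of Raynaud and Tamagawa \cite{Ra,Ta}, and a degree argument in the spirit of the semistability results for periodic Higgs bundles in \cite{LSZ}.

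\subsubsection{Consequences}
First, $V_\chi(s)$ is irreducible for most $\chi$. This leads to Theorem~\ref{thm:A} through the period maps of \cite{BS}. Second, if $V_\chi(s)\cong V_\chi(t)$ for many $\chi$, then the local points of $s$ and $t$ modulo $\ell$ differ by a class whose prime-to-$\ell$ order is bounded independently of $\ell$. This leads to Theorem~\ref{thm:B}.

\subsection{Overview of sections}
Section~\ref{s:prelim} collects facts on Selmer sections. Section~\ref{s:FL} contains the geometry in characteristic $\ell$ and is independent of the rest. Section~\ref{s:KP} constructs the families and proves irreducibility. Theorem~\ref{thm:A} is proved in Section~\ref{s:period}, Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{s:fibres}, and Theorem~\ref{thm:D} in Section~\ref{s:fermat}.

\section{Preliminaries: Selmer sections}\label{s:prelim}

We take $\Kb=\Qb\subset\mathbb C$ and write $\varrho$ for complex conjugation. The following elementary facts are used throughout.

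\begin{enumerate}
\item[(S1)] Selmer sections remain Selmer under finite extension of $K$ and under pushforward along morphisms. Suppose $X'\to X$ is connected finite \'etale and $s(G_K)\subseteq\pi_1(X')$. Then $s$ is a Selmer section of $X'$, and its local points on $X$ lift to local points on $X'$. Indeed, the trivial coset is a $G_u$-fixed point of the fibre.
\item[(S2)] If a local system extends to a smooth proper model of $X$ outside a finite set $\Sigma$, then its pullback along a Selmer section is unramified outside $\Sigma$. By Hermite--Minkowski, all Selmer sections of $X$ therefore lift to a given finite \'etale cover over one finite extension of $K$.
\item[(S3)] In characteristic $0$, let $U\to B$ be the complement of a relative \'etale divisor in a smooth proper family of curves. Let $U'\to U$ be a torsor under a constant finite $p$-group. If $\pi_1(B)$ acts unipotently on $H^1(U_{\bar b},\F_p)$, then it acts unipotently on $H^1(U'_{\bar b},\F_p)$, and so on the $H^1$ of the smooth completion. This holds because the pushforward of $\F_p$ to $U$ is an iterated extension of constant sheaves.
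\end{enumerate}

Applying (S3) to $U=\mathbb P^1\setminus\{0,1,\infty\}$ verifies hypothesis (i) of Theorem~\ref{thm:C} for the Fermat curve of degree $p^m$ over $\Q(\mu_{p^m})$.

\begin{thm}\label{thm:known}
Let $Y/K$ be a smooth projective curve of genus $\geq2$, with Jacobian $J_Y$.
\begin{enumerate}
\item \textup{(\cite[Theorem~1.1]{Po1})} Two sections of $Y$, or of $J_Y$, which are conjugate at a set of places of density one are conjugate.
\item \textup{(\cite[Theorem~8.2]{Sto}, with (1))} A Selmer section whose points $y_u(s)$ all lie in a fixed finite subscheme of $Y$ arises from a $K$-point of that subscheme.
\item \textup{(\cite[Theorem~C]{Mo})} If $v\mid p$, then distinct points of $Y(K_v)$ give non-conjugate sections of $\pi_1^{(p)}(Y_{K_v})$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:torsion}
Let $s,t$ be Selmer sections of $Y$, and let $N\geq1$. Suppose that, for $u$ in a set of density one, the reduction of $N[y_u(t)-y_u(s)]$ modulo $u$ has order a power of the residue characteristic. Then there is $P\in J_Y(K)$ with $[y_u(t)-y_u(s)]=P$ for every finite place $u$.
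\end{lem}

\begin{proof}
The difference of $t$ and $s$ is a class $c\in H^1(G_K,TJ_Y)$, where $T$ denotes the full Tate module. Its restriction to $G_u$ is the Kummer class of $[y_u(t)-y_u(s)]$. For each prime $q$, the $q$-component of $Nc$ vanishes locally at a set of density one, so it vanishes by Theorem~\ref{thm:known}(1). Hence $Nc=0$, and $c$ is the Kummer class of some $P\in J_Y(K)[N]$. The Kummer map on $J_Y(K_u)$ is injective, which gives the result.
\end{proof}

\section{Fontaine--Laffaille modules over the Jacobian}\label{s:FL}

Fix integers $e\geq3$ and $h\geq2$ with $\gcd(h,e-2)=1$, and put
\[
r_0=h,\qquad r_1=h+e-2,\qquad r=r_0+r_1.
\]
Thus $r_0$ and $r_1$ are coprime. Let $\ell\equiv1\pmod e$ be a prime, let $k=\overline\F_\ell$, and let $\mathsf W$ be the ring of Witt vectors of $k$.

\subsection{Cyclic data and Picard bundles}

\begin{defi}
A \emph{cyclic datum} consists of a smooth projective curve $C/\mathsf W$ of genus $h$, a divisor $D\subset C$ which is \'etale of degree $e$ over $\mathsf W$, and a line bundle $M$ with an isomorphism $M^e\cong\cO(D)$. It defines a $\mu_e$-cover $Z=\Spec\bigoplus_{j=0}^{e-1}M^{-j}$ of $C$. Let $\psi$ be the character by which $\mu_e$ acts on $M^{-1}$.
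\end{defi}

Let $J=\Pic^0(C_k)$, and let $\cP$ be a Poincar\'e bundle on $C_k\times J$, normalised at a point of $C_k$. The $\psi$-parts of $R^1\pr_*\cP$ and $\pr_*(\cP\otimes\omega_Z)$, formed on $Z_k\times J$, are
\[
G^0=R^1\pr_*(\cP\otimes M^{-1}),\qquad G^1=\pr_*(\cP\otimes\omega_C\otimes M^{e-1}).
\]
These are vector bundles on $J$ of ranks $r_0$ and $r_1$. Put $G=G^0\oplus G^1$. Degrees on $J$ are taken with respect to the theta polarisation. The first Chern classes of $G^0$ and $G^1$ are numerically $\Theta$ and $-\Theta$, so $\deg G^0=-\deg G^1>0$. Write $\Fr$ for the absolute Frobenius of $J$.

\begin{lem}\label{lem:ss}
There is $\ell_0=\ell_0(h,e)$ such that, for $\ell>\ell_0$, all the bundles $\Fr^{m*}G^0$ and $\Fr^{m*}G^1$ with $m\geq0$ are semistable.
\end{lem}

\begin{proof}
The bundles $G^1$ and $[-1]^*(G^0)^\vee$ are Picard bundles of degree $\geq2h-1$. In characteristic $0$ such bundles are stable \cite{Ke,EL}. The moduli stack of curves has finite type over $\Z$, and semistability is an open condition. So it fails in only finitely many characteristics. On an abelian variety, Frobenius pullback preserves semistability \cite{MR}.
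\end{proof}

From now on $\ell>\ell_0$. The bundle $\cP^\ell$ is the Frobenius pullback of $\cP$, so it has a canonical connection relative to $J$. Let $\cH$ be the $\psi$-part of $H^1_\dR(Z_k\times J/J,\cP^\ell)$. Since $\cP^\ell\cong(1\times[\ell])^*\cP$, the Hodge filtration is an exact sequence
\begin{equation}\label{eq:hodge}
0\to[\ell]^*G^1\to\cH\to[\ell]^*G^0\to0.
\end{equation}
The lifting $Z$ gives the Deligne--Illusie decomposition $\cO\oplus\Omega^1[-1]\simeq F_*\Omega^\bullet$ on the Frobenius twist of $Z_k$ \cite{DI}. It is $\cO$-linear, and it is functorial in the lifting. Tensor it with the Frobenius twist of $\cP$, push forward to $J$, and use $\psi^\ell=\psi$. This gives an isomorphism
\begin{equation}\label{eq:phi}
\varphi\colon\Fr^*G\xrightarrow{\ \sim\ }\cH.
\end{equation}
Both \eqref{eq:hodge} and \eqref{eq:phi} depend only on the datum modulo $\ell^2$. At a point $x$ of $J$ over a perfect field, we obtain a Frobenius-semilinear bijection $\varphi_x\colon G(x)\to\cH(x)$, and $\gr\cH(x)=G(\ell x)$.

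\subsection{Relation with Galois representations}

Objects attached to a second datum $(C,D',M')$ on the same curve $C$ carry a prime.

\begin{defi}
Let $x\in J(k)$ have order prime to $\ell$, and put $x_i=\ell^ix\in\langle x\rangle$ for $i\in\Z$.

A \emph{subchain} at $x$ is a family of graded subspaces $N_i\subseteq G(x_i)$ with $\gr\varphi(N_i)=N_{i+1}$. The $N_i$ all have the same dimension, called the \emph{rank}.

A \emph{morphism} at $x$ is a family of graded linear maps $\alpha_i\colon G(x_i)\to G'(x_i)$ such that $\varphi'\alpha_i\varphi^{-1}$ respects the Hodge filtrations and induces $\alpha_{i+1}$.
\end{defi}

Let $\widetilde C\to C$ be a torsor under a finite abelian group of order prime to $\ell$, and let $\chi$ be a $\Qb_\ell$-valued character of this group. Let $x\in J(k)$ be the class of the $\chi$-eigensheaf of $\cO_{\widetilde C_k}$. Put $\widetilde Z=Z\times_C\widetilde C$, and let $V$ be the $\psi\chi$-eigenspace in the $\Qb_\ell$-valued $H^1$ of its geometric generic fibre. This is a crystalline representation of the absolute Galois group of $\mathsf W[1/\ell]$. For a subrepresentation $W$, let $t(W)$ be the dimension of $\mathrm{Fil}^1$ on the component of $D_\dR(W)$ belonging to the tautological embedding. Thus $t(V)=r_1$.

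\begin{lem}\label{lem:dict}
\begin{enumerate}
\item A subrepresentation $W\subseteq V$ gives a subchain at $x$ of rank $\dim W$ with $\dim N_0^1=t(W)$.
\item An isomorphism $V\cong V'$ gives a morphism at $x$ with $\alpha_0\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
In weights $0$ and $1$, the Fontaine--Laffaille functor is exact and fully faithful, and its image is closed under subobjects \cite{FL}. For the version with coefficients see \cite[\S2.4.1]{CHT}. The module attached to the mod $\ell$ \'etale $H^1$ of $\widetilde Z$ is $H^1_\dR(\widetilde Z_k)$, with its Hodge filtration and divided Frobenius \cite{FM}. The divided Frobenius is the Deligne--Illusie map; see for instance \cite[\S1]{TVX}.

Work over a finite extension of $\Q_\ell$ over which all the data are defined, with residue field $\F\subset k$. The reduction of the natural lattice in $V$ corresponds to the $\psi\chi$-part of $H^1_\dR(\widetilde Z_k)\otimes_{\F_\ell}\F$. Decomposing under the embeddings $\F\to k$, this is the sum of the spaces
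\[
H^1_\dR(\widetilde Z_k)[\psi\chi^{\ell^i}]=\cH(x_{i-1}),\qquad i\bmod[\F:\F_\ell].
\]
The Deligne--Illusie map commutes with \'etale base change, so the divided Frobenius is the sum of the maps $\varphi_{x_i}$.

For (1), intersect $W$ with the lattice and reduce. The graded pieces of a strongly divisible lattice are torsion-free, so reduction preserves Hodge numbers. For (2), scale the isomorphism so that it is integral with non-zero reduction. If $\alpha_0$ were zero, then all later $\alpha_i$ would be zero. By periodicity, the reduction would then be zero.
\end{proof}

\subsection{The generic point}

Call a point $x$ \emph{ordinary} if the composite $G^0(x)\to\cH(x)\to G^0(\ell x)$ is bijective.

\begin{lem}
The ordinary points form a dense open subset of $J$.
\end{lem}

\begin{proof}
Put $E=\frac{\ell-1}{e}D$. At a line bundle $L$, the composite is the Frobenius map
\[
H^1(C_k,L\otimes M^{-1})\to H^1\bigl(C_k,(L\otimes M^{-1})^\ell(E)\bigr).
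\]
The line bundle $L\otimes M^{-1}$ has degree $-1$. The effective divisor $E$ has degree $\ell-1$, and its multiplicities are less than $\ell$. Under these conditions the map is bijective for general $L$, by Tamagawa's extension \cite[Theorem~2.5]{Ta} of Raynaud's theorem on theta divisors.
\end{proof}

At an ordinary point, $\varphi_x^{-1}(G^1(\ell x))$ is the graph of a linear map $\theta_x\colon G^1(x)\to G^0(x)$. Identifying $G^1(x)$ with this graph, $\varphi_x$ induces a graded semilinear bijection $\tau_x\colon G(x)\to G(\ell x)$. Two facts follow directly from the definitions.

\begin{enumerate}
\item[(O1)] For a graded subspace $N\subseteq G(x)$, we have $\dim(\gr\varphi N)^1\leq\dim N^1$. Equality holds exactly when $\theta_xN^1\subseteq N^0$, and in that case $\gr\varphi N=\tau_xN$.
\item[(O2)] Let $x$ be ordinary for two data, and let $\alpha\colon G(x)\to G'(x)$ be graded. Then $\varphi'\alpha\varphi^{-1}$ is filtered exactly when $\alpha\theta_x=\theta'_x\alpha$, and in that case it induces $\tau'_x\alpha\tau_x^{-1}$.
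\end{enumerate}

Define linear maps $\theta_{x,i}\colon G^1(x)\to G^0(x)$, whenever $x,\ell x,\dots,\ell^ix$ are ordinary, by
\[
\theta_{x,0}=\theta_x,\qquad\theta_{x,i+1}=\tau_x^{-1}\theta_{\ell x,i}\tau_x.
\]
In local frames, the $\ell^{i+1}$-th powers of the entries of $\theta_{x,i}$ are regular functions of $x$.

For a graded subspace $N$, put $\delta(N)=r_0\dim N^1-r_1\dim N^0$. By coprimality, $\delta(N)=0$ only for $N=0$ and $N=G(x)$. Call a family of maps $G^1(x)\to G^0(x)$ \emph{stable} if $\delta(N)<0$ for every other graded subspace $N$ which it preserves, over an algebraic closure.

Let $\Omega$ be the perfect closure of $k(J)$, and let $\xi\in J(\Omega)$ be the generic point. Multiplication by $\ell$ induces an embedding $j\colon\Omega\to\Omega$. We have $G(\ell\xi)=j^*G(\xi)$ and $\theta_{\ell\xi,i}=j^*\theta_{\xi,i}$.

\begin{lem}\label{lem:stable}
The family $(\theta_{\xi,i})_{i\geq0}$ is stable.
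\end{lem}

\begin{proof}
Conjugation by $\tau_\xi$ carries the span of the $\theta_{\xi,i}$ with $i\geq1$ onto the span of all the $\theta_{\ell\xi,i}$. The latter has the same dimension as the span of all the $\theta_{\xi,i}$. So $\tau_\xi$ carries the span of all the $\theta_{\xi,i}$ onto the span of all the $\theta_{\ell\xi,i}$.

Suppose that $\delta$ takes a positive value on some preserved subspace. Since $\delta(N+N')+\delta(N\cap N')=\delta(N)+\delta(N')$, there is a smallest preserved subspace $N$ on which $\delta$ is maximal. By uniqueness, $N$ is defined over $\Omega$ and its formation commutes with field extension. Hence $\tau_\xi N=j^*N$, and (O1) gives $\gr\varphi N=j^*N$.

For some $m$, the subspace $N$ is defined over $k(J)^{1/\ell^m}$. It then determines a saturated graded subsheaf $\cN\subseteq\Fr^{m*}G$. Regard $\Fr^*\cN$ as a subsheaf of $\Fr^{m*}\cH$, with the filtration induced by \eqref{eq:hodge}. Its associated graded agrees generically with the saturated sheaf $[\ell]^*\cN$, so it is a subsheaf of $[\ell]^*\cN$ of the same rank. Therefore
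\[
\ell\deg\cN=\deg\Fr^*\cN\leq\deg[\ell]^*\cN=\ell^2\deg\cN,
\]
and $\deg\cN\geq0$. But Lemma~\ref{lem:ss} gives
\[
\deg\cN\leq\ell^m\Bigl(\frac{\dim N^0}{r_0}-\frac{\dim N^1}{r_1}\Bigr)\deg G^0<0,
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:sub}
There is a proper closed subset $\Xi\subset J$, depending only on the datum modulo $\ell^2$, with the following property. If $x\in J(k)\setminus\Xi$ has order prime to $\ell$, then every subchain at $x$ of rank $d$ with $0<d<r$ satisfies $\dim N_0^1<dr_1/r$.
\end{prop}

\begin{proof}
Choose $n$ such that $\theta_{\xi,0},\dots,\theta_{\xi,n}$ span all the $\theta_{\xi,i}$. Grassmannians are proper, so stability is an open condition. There is therefore a dense open $U\subseteq J$ on which the family $(\theta_{x,i})_{i\leq n}$ is defined and stable. Put $m=(r+1)(n+1)$ and $\Xi=\bigcup_{a=1}^m[\ell^a](J\setminus U)$.

If $x\notin\Xi$, then $x_{-m},\dots,x_{-1}$ lie in $U$. By (O1), $\dim N_i^1$ is non-increasing for $-m\leq i\leq0$, and it can drop at most $r$ times. So it is constant on some range $i,\dots,i+n+1$ inside this interval. By (O1) again, $N_i$ is preserved by $\theta_{x_i,0},\dots,\theta_{x_i,n}$. Hence $\delta(N_i)<0$, which says that $\dim N_i^1<dr_1/r$. Finally $\dim N_0^1\leq\dim N_i^1$.
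\end{proof}

\begin{prop}\label{prop:compare}
Suppose that two data on $C$ admit a morphism with $\alpha_0\neq0$ at a Zariski-dense set of points $x$. Then $(e-2)(h-1)[M'\otimes M^{-1}]\in J(k)$ has $\ell$-power order.
\end{prop}

\begin{proof}
Fix $n$. By (O2), at a dense set of points $x$ there is a non-zero graded map intertwining $\theta_{x,i}$ and $\theta'_{x,i}$ for $i\leq n$. By semicontinuity, there is such a map at $\xi$. As $n$ is arbitrary, some non-zero graded $\alpha\colon G(\xi)\to G'(\xi)$ intertwines $\theta_{\xi,i}$ and $\theta'_{\xi,i}$ for all $i$.

The values of $\delta$ on the kernel and the image of $\alpha$ add up to zero. So Lemma~\ref{lem:stable} shows that $\alpha$ is bijective, and hence that it is unique up to a scalar. In particular $\tau'_\xi\alpha\tau_\xi^{-1}$ is a multiple of $j^*\alpha$.

For some $m$, the line spanned by $\alpha$ determines a saturated subsheaf $\cA\subseteq\Fr^{m*}\mathcal Hom_{\gr}(G,G')$. It is reflexive of rank one, hence invertible. By (O2), $\Fr^*\cA$ consists of filtered maps $\Fr^{m*}\cH\to\Fr^{m*}\cH'$. Passing to the associated graded gives a non-zero map $\Fr^*\cA\to[\ell]^*\cA$. As before, $\deg\cA\geq0$.

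Put $Q_i=\det G'^i\otimes(\det G^i)^{-1}$, a line bundle of degree zero. The determinants of the two components of $\alpha$ are non-zero maps $\cA^{r_i}\to Q_i^{\ell^m}$. Their divisors of zeros have degree $\leq0$, so both maps are isomorphisms. Thus $Q_0^{r_1}\otimes Q_1^{-r_0}$ has $\ell$-power order.

Adding a point $z$ to a line bundle on $C_k$ multiplies the determinant of cohomology by $\cP|_{z\times J}$. So, under the autoduality of $J$, the classes of $Q_0$ and $Q_1$ are $\mu$ and $(e-1)\mu$, where $\mu=[M'\otimes M^{-1}]$. It remains to note that
\begin{equation}\label{eq:numerics}
r_1-(e-1)r_0=-(e-2)(h-1).\qedhere
\end{equation}
\end{proof}

\begin{lem}\label{lem:count}
A proper closed subset of $J$ contains $O(N^{2h-2})$ points of $J[N]$, for $N$ prime to $\ell$.
\end{lem}

\begin{proof}
Let $\Xi$ be an irreducible subvariety of dimension $d<h$. Cut it by the pullbacks under $[N]$ of $d$ general hyperplane sections through $0$. The intersection is finite, contains $\Xi\cap J[N]$, and has degree $N^{2d}\deg\Xi$.
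\end{proof}

\section{Twisted Kodaira--Parshin families}\label{s:KP}

Let $X$ be a proper hyperbolic polycurve. Let $X\to S$ be the top step of its tower, with fibres of genus $g$. Fix a prime $p$ and a power $e\geq3$ of $p$ with $\gcd(2g-1,e-2)=1$. Such a power exists: take $e$ congruent to $0$ or $1$ modulo each prime factor of $2g-1$. Put $h=e(g-1)+1$. Then $\gcd(h,e-2)=\gcd(2g-1,e-2)=1$, as required in Section~\ref{s:FL}.

\subsection{The construction}

\begin{lem}\label{lem:family}
After a finite extension of $K$, which we take to contain $\mu_e$, there exist
\begin{itemize}
\item a finite \'etale cover $S'\to S$, and a cyclic \'etale cover $\pi\colon\cC\to X\times_SS'$ of degree $e$ with geometrically connected fibres over $S'$;
\item a finite \'etale cover $B\to\cC$ with $B$ geometrically connected;
\item a line bundle $\cM$ on $C=\cC\times_{S'}B$ with $\cM^e\cong\cO(D)$, where $D$ is the orbit of the tautological section $c\colon B\to C$ under the deck group of $\pi$.
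\end{itemize}
If $X$ is a curve, we may take $S'=\Spec K$ and take $B_{\Kb}\to X_{\Kb}$ to be Galois of $p$-power degree.
\end{lem}

\begin{proof}
Work over $\Kb$. Polycurves and their finite \'etale covers are $K(\pi,1)$ spaces. So every cohomology class of positive degree with finite coefficients dies on a finite \'etale cover. After passing to a cover $S'$, choose a section of exact order $e$ of the relative $H^1$ with coefficients in $\Z/e$. The obstruction to lifting it to a torsor lies in $H^2(S',\Z/e)$, and we kill it by enlarging $S'$. This gives $\cC$.

Let $B_1\to\cC$ be a component of the finite \'etale scheme of $e$-th roots of $\cO(D)$ in the relative Picard scheme. Because of the section $c$, the universal root is represented by a line bundle $\cM_1$. The bundle $\cM_1^e(-D)$ is pulled back from $B_1$. It becomes an $e$-th power on a cover which kills its class in $H^2(B_1,\mu_e)$.

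If $X$ is a curve, then $B_1\to\cC$ is abelian of exponent dividing $e$, and any connected cyclic cover of $B_1$ of degree $e$ kills the class. Now take the Galois closure over $X$.
\end{proof}

Let $Z\to C$ be the $\mu_e$-cover defined by $\cM$, and let $J=\Pic^0(C/B)$. Let $C_n\to C$ be the pullback of $[p^n]\colon J\to J$ along the Abel--Jacobi map based at $c$. Then
\[
Z_n=Z\times_CC_n\to B
\]
is a smooth proper family of curves with an action of $\mu_e\times J[p^n]$. Fix a finite set $\Sigma$ of places, containing those above $p\infty$, outside which all these data have good reduction. It can be chosen independently of $n$.

\subsection{Representations attached to sections}

Let $s$ be a Selmer section of $B$. Pulling back $J[p^n]$ along $s$ gives a finite Galois module. Its splitting field $K_n(s)$ is unramified outside $\Sigma$. Let $\chi$ be a $\Qb$-valued character of this module, and let $\lambda\colon\Qb\to\Qb_\ell$ be an embedding, for any prime $\ell$. Define $V_{\chi,\lambda}(s)$ to be the $\lambda(\psi\chi)$-eigenspace in the pullback along $s$ of the relative $H^1$ of $Z_n/B$ with coefficients in $\Qb_\ell$. It is an $r$-dimensional representation of $G_{K_n(s)}$.

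Locally, this representation is part of the cohomology of a curve. So it is de Rham at all places above $\ell$, and crystalline at those outside $\Sigma$. At places outside $\Sigma$ and not above $\ell$ it is unramified. Its Frobenius polynomial there is the image under $\lambda$ of a polynomial over $\Qb$ which is independent of $\lambda$, and whose roots are Weil numbers of weight $1$. Poincar\'e duality gives
\begin{equation}\label{eq:dual}
V_{\chi,\lambda\varrho}(s)\cong V_{\chi,\lambda}(s)^\vee(-1).
\end{equation}

Let $W$ be a de Rham $\Qb_\ell$-representation of the Galois group of a number field, and let $\iota\colon\Qb\to\Qb_\ell$ be an embedding. Write $t_\iota(W)$ for the sum of the jumps of the Hodge filtration on the $\iota$-component of $D_\dR(W)$. Recall that a de Rham character $\eta$ comes from an algebraic Hecke character \cite[Chapters~II--III]{Se}. If it has weight $d$, then
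\begin{equation}\label{eq:hecke}
t_\lambda(\eta)+t_{\lambda\varrho}(\eta)=d.
\end{equation}
We call a representation \emph{strongly irreducible} if it is irreducible on every open subgroup.

\begin{prop}\label{prop:irred}
Let $\varepsilon>0$, and let $n$ be large in terms of $\varepsilon$ and the family. For every Selmer section $s$ of $B$, and for all characters $\chi$ outside a proportion $\varepsilon$, the representation $V_{\chi,\lambda}(s)$ is strongly irreducible for every $\lambda$.
\end{prop}

\begin{proof}
\emph{Step 1: one coefficient field.} Fix a prime $\ell>\ell_0$ with $\ell\equiv1\pmod e$, unramified in $K$ and lying under no place of $\Sigma$. Fix an $\ell$-adic embedding $\lambda$. Each of $\lambda$ and $\lambda\varrho$ determines a place of $K$, and the local point of $s$ at that place gives a cyclic datum over $\mathsf W$. As $s$ varies, only finitely many data occur modulo $\ell^2$.

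Apply Lemma~\ref{lem:dict}(1), Proposition~\ref{prop:sub} and Lemma~\ref{lem:count}. For all $\chi$ outside a proportion $\varepsilon$, and for $\iota\in\{\lambda,\lambda\varrho\}$, every non-zero proper subspace $W\subset V_{\chi,\iota}(s)$ preserved by inertia at $\iota$ satisfies
\begin{equation}\label{eq:slope}
t_\iota(W)<\frac{r_1}{r}\dim W.
\end{equation}

Fix such a $\chi$, and put $V=V_{\chi,\lambda}(s)$. Let $F/K_n(s)$ be the extension cut out by the component group of the Zariski closure of the Galois image. A crystalline representation with finite image is unramified, so $F$ is unramified above $\ell$. Suppose that $W\subset V$ is preserved by $G_F$ and has dimension $d$ with $0<d<r$. Then $t_\lambda(W)<dr_1/r$.

Now consider the annihilator $W^\perp\subset V_{\chi,\lambda\varrho}(s)$. By \eqref{eq:dual} we have $t_{\lambda\varrho}(V)=r_0$, and so $t_{\lambda\varrho}(W^\perp)=r_1-d+t_{\lambda\varrho}(W)$. Applying \eqref{eq:slope} to $W^\perp$ gives $t_{\lambda\varrho}(W)<dr_0/r$. Adding the two bounds contradicts \eqref{eq:hecke} for $\det W$. So $V$ is strongly irreducible.

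\emph{Step 2: all coefficient fields.} Let $\lambda'$ be arbitrary. Suppose that $W'\subseteq V_{\chi,\lambda'}(s)$ has dimension $d$ and is preserved by an open subgroup. Its determinant comes from an algebraic Hecke character. Let $\eta$ be the $\lambda$-adic realisation of that character, and let $\mathbf G$ be the Zariski closure of the Galois image on $V\oplus\eta$. The group $\mathbf G^\circ$ is reductive.

For almost all Frobenius elements $\sigma$, the number $\eta(\sigma)$ is an eigenvalue of $\sigma$ on $\bigwedge^dV$. By Chebotarev's theorem, this holds for all $\sigma\in\mathbf G$. By Step~1, the connected centre of $\mathbf G^\circ$ acts on $V$ by scalars. So $\eta^r(\det V)^{-d}$ is trivial on the connected centre, and hence on $\mathbf G^\circ$. It follows that $r\,t_\lambda(\eta)=dr_1$. Since $r$ and $r_1$ are coprime, $d$ is $0$ or $r$.
\end{proof}

\section{Period maps and monodromy}\label{s:period}

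We now combine irreducibility with the period maps of \cite{BS}. Coprimality of the Hodge numbers gives all the information on monodromy that we need.

\subsection{A monodromy estimate}

Restrict the construction of Section~\ref{s:KP} to a connected component $B_0$ of a complex fibre of $B\to S'$. We obtain \'etale covers $\pi\colon C_0\to Y_0$ and $f\colon B_0\to Y_0$ of a curve of genus $g$. On $C_0\times B_0$, the divisor $D$ is the preimage of the diagonal of $Y_0\times Y_0$. Put $J_0=\Pic^0(C_0)$.

A character $\chi$ of $J_0[p^n]$ determines a line bundle $L_\chi$ on $C_0$ and a summand $\V_\chi$ of the relative $H^1$ of $Z_n/B_0$. Up to a common twist by a torsion line bundle, the Hodge bundles of $\V_\chi$ are
\[
E^0_\chi=R^1\pr_*(L_\chi\otimes\cM^{-1}),\qquad E^1_\chi=\pr_*(L_\chi\otimes\omega_{C_0}\otimes\cM^{e-1}).
\]
We have $D^2=-e(2g-2)\deg f$ and $D\cdot\omega_{C_0}=e(2g-2)\deg f$. Riemann--Roch therefore gives
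\[
\deg E^0_\chi=-\tfrac12(\cM^2+\cM\cdot\omega_{C_0})=-(g-1)(1-1/e)\deg f\neq0.
\]
In particular $\V_\chi$ has infinite monodromy. Put $N_0=(e-2)(h-1)\deg f$.

\begin{lem}\label{lem:mono}
There is a constant $\kappa$, depending only on $r$, with the following property. Let $O$ be a set of characters such that each $\V_\chi$ with $\chi\in O$ is isotypic under its connected monodromy group. Suppose that the monodromy orbit of the Hodge filtration on a fibre of $\bigoplus_{\chi\in O}\V_\chi$ has Zariski closure of dimension $\leq r^2$. Then $N_0\pi_*L_\chi\in\Pic^0(Y_0)$ takes at most $\kappa$ values for $\chi\in O$.
\end{lem}

\begin{proof}
Let $\fm=\bigoplus_a\fm_a$ be the complex monodromy Lie algebra of $H^1(Z_n/B_0)$, written as a sum of simple ideals. It is semisimple, and at every point it is normalised by the Hodge grading \cite[Theorem~1]{An}. So the grading operator has the form $\sum_aH_a+H'$, where $H_a\in\fm_a$ and $H'$ commutes with $\fm$.

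For $\chi\in O$, the fibre of $\V_\chi$ is a tensor product of irreducible modules of the $\fm_a$ and a multiplicity space, on which $H'$ acts. The grading has exactly two eigenvalues, so it is non-scalar on exactly one tensor factor. The product of the dimensions of the other factors divides both $r_0$ and $r_1$, so it equals $1$. The non-scalar factor is not the multiplicity space, because the monodromy is infinite. Thus $\V_\chi$ is an irreducible module of a single ideal $\fm_a$, and $H_a\neq0$.

Each ideal which occurs in this way contributes at least one dimension to the orbit, through the negative eigenspace of $\mathrm{ad}\,H_a$. So at most $r^2$ ideals occur. The number of irreducible $r$-dimensional modules of a simple Lie algebra is bounded in terms of $r$. Hence the $\V_\chi$ fall into a bounded number $\kappa$ of isomorphism classes of $\fm$-modules.

Let $\chi$ and $\chi'$ lie in the same class. Then $\V_{\chi'}$ is the twist of $\V_\chi$ by a rank one local system. This isomorphism preserves the Hodge filtrations, since on both sides the grading is $H_a$ plus a scalar. So there is a line bundle $\cN$ with $E^i_{\chi'}\cong E^i_\chi\otimes\cN$ for $i=0,1$.

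Represent $L_{\chi'}\otimes L_\chi^{-1}$ by a divisor $A=\sum n_zz$, and put $\cM_A=\bigotimes_z\cM|_{z\times B_0}^{n_z}$. Taking determinants gives $\cN^{r_0}\cong\cM_A$ and $\cN^{r_1}\cong\cM_A^{e-1}$. By \eqref{eq:numerics}, the order of $\cM_A$ divides $(e-2)(h-1)$. Since $\cM_A^e\cong f^*\cO(\pi_*A)$, applying $f_*$ shows that $N_0\pi_*A=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

We use induction on the dimension, the case of dimension zero being trivial. Suppose that $X(K_v)^\Sel$ is infinite. Apply Lemma~\ref{lem:family}, say with $p=2$ and $e=4$. By (S1) and (S2), after enlarging $K$ there are Selmer sections $s_i$ of $B$ and distinct points $b_i\in B(K_v)$ such that $s_i|_{G_v}$ arises from $b_i$.

By induction, the $b_i$ have finitely many images in $S(K_v)$. Passing to a subsequence, we may assume that they converge and that they lie on one geometrically connected component $B_0$ of a fibre of $B\to S'$. Define $C_0$, $Y_0$ and $J_0$ over $K_v$ as above. Let $\ell$ be the residue characteristic of $v$. Let $\lambda\colon\Qb\to\Kb_v=\Qb_\ell$ be the embedding defining $G_v$, and fix an isomorphism $\Kb_v\cong\mathbb C$. Taking $b_i$ as base point identifies the pullback of $J[p^n]$ along $s_i$ with $J_0[p^n]$.

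\subsubsection{Choosing the character}
Identify the characters of $J_0[p^n]$ with $H^1(C_{0,\Kb_v},\Z/p^n)$. Here $G_v$ acts on characters through $J_0[p^n]$ only, and not on their values. The norm of line bundles corresponds to the trace map $\pi_*$ on cohomology.

The group $G_v$ has finitely many open subgroups of index $\leq\kappa$. Their intersection contains an element $\sigma_0$ acting non-trivially on $H^1(Y_{0,\Kb_v},\Z_p)$, because the determinant of this module is $\Z_p(-g)$. As $\pi_*\pi^*=e$, the map $(\sigma_0-1)N_0\pi_*$ is non-zero on $H^1(C_{0,\Kb_v},\Z_p)$. So for large $n$, at least three quarters of the characters $\chi$ satisfy
\begin{equation}\label{eq:orbit}
\text{the $G_v$-orbit of $N_0\pi_*\chi$ has more than $\kappa$ elements.}
\end{equation}
Fix such an $n$, large enough for Proposition~\ref{prop:irred} with $\varepsilon=1/4$. Then there is one $\chi$ satisfying \eqref{eq:orbit} for which $V_{\chi,\lambda}(s_i)$ is strongly irreducible for infinitely many $i$. Let $O$ be the $G_v$-orbit of $\chi$.

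The image of $\pi_1(B_{0,\Kb_v})$ in $\pi_1(B)$ is normal and acts trivially on $J[p^n]$. By strong irreducibility and Clifford's theorem, $\V_\chi$ is isotypic under its connected monodromy group. By conjugation, the same holds for every character in $O$.

By Hermite--Minkowski, the fields $K_n(s_i)$ all lie in one number field $F$. Faltings' lemma \cite[Lemma~2.3]{LV} says that there are finitely many semisimple $\Q_\ell$-representations of $G_F$ of given dimension which are unramified, integral and pure of weight $1$ outside a given finite set. Apply it to the pullbacks of $H^1(Z_n/B)$ along the $s_i$. After passing to a subsequence, the irreducible representations $V_{\chi,\lambda}(s_i)$ of $G_F$ are all isomorphic.

Write $V_\chi(b)$ for the $\psi\chi$-eigenspace in the $H^1$ of the fibre of $Z_n$ at $b$, with coefficients in a finite extension $E/\Q_\ell$ containing the values of $\psi\chi$. We obtain isomorphisms $\beta_i\colon V_\chi(b_1)\to V_\chi(b_i)$ which are equivariant for an open subgroup of $G_v$.

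\subsubsection{Bounding the period image}
We may assume that all the $b_i$ lie in a closed disc $U\subset B_0^{\mathrm{an}}$ on which the Gauss--Manin connection of $Z_n$ is trivial. Let $\mathsf D(b)$ be $D_{\mathrm{pst}}$ of the $\Q_\ell$-valued $H^1$ of the fibre at $b$. By \cite[Theorem~3.3]{BS}, there are unique isomorphisms of $(\varphi,N,G_v)$-modules
\[
T_i\colon\mathsf D(b_1)\to\mathsf D(b_i)
\]
which induce parallel transport on de Rham cohomology over $\Kb_v$. They commute with $\mu_e\times J_0[p^n]$, since parallel transport does.

Let $\mathsf D_\chi$ be the $\psi\chi$-part of $\mathsf D(b_1)\otimes_{\Q_\ell}E$. It is free of rank $r$ over $\Q_\ell^{\mathrm{nr}}\otimes E$. Let $R$ be the $E$-algebra of its linear endomorphisms which commute with $\varphi$. Frobenius-invariant vectors which are independent over $\Q_\ell$ remain independent over $\Q_\ell^{\mathrm{nr}}$. Hence $\dim_ER\leq r^2$. Put $\alpha_i=T_i^{-1}\circ D_{\mathrm{pst}}(\beta_i)\in R^\times$.

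For each character in $O$, choose $\sigma\in G_v$ such that the character is $\sigma\chi$. Conjugate by $\sigma$, and then extend scalars along $\Q_\ell^{\mathrm{nr}}\otimes E\to\Kb_v$. This gives an $E$-linear action of $R$ on the $\psi\cdot\sigma\chi$-part of the de Rham cohomology at $b_1$ over $\Kb_v$. Since $T_i$ commutes with $\sigma$, the element $\alpha_i$ acts there as $T_i^{-1}\circ D_{\mathrm{pst}}(\sigma\beta_i\sigma^{-1})$. So it carries the Hodge filtration at $b_1$ to the parallel transport of the Hodge filtration at $b_i$.

Consequently, the period map of $\bigoplus_{\chi'\in O}\V_{\chi'}$ sends all the $b_i$ into one orbit of the algebraic group $(R\otimes_E\Kb_v)^\times$. The closure of this orbit has dimension $\leq r^2$. A non-zero analytic function on a closed disc has finitely many zeros, so the whole period image of $U$ lies in this closure.

By \cite[Lemma~5.2 and Proposition~5.3]{BS}, applied over a finite extension of $K_v$, the Zariski closure of the period image contains the monodromy orbit of the Hodge filtration. Lemma~\ref{lem:mono} now contradicts \eqref{eq:orbit}.\qed

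\section{The fibres of the localisation map}\label{s:fibres}

In this section $X=Y$ is a curve. Then $C$ is a constant family, and we regard $J$ as the Jacobian of a fixed curve over $K$. In particular, the characters $\chi$ do not depend on the section.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Gamma$ be the kernel of $\Delta_Y\to\Delta_Y^{(p)}$. After conjugating $t$, we may assume that $s\equiv t$ modulo $\Gamma$. By Theorem~\ref{thm:known}(1), it suffices to prove that $y_u(s)=y_u(t)$ for every finite place $u$. For this we may enlarge $K$.

Choose the family of Lemma~\ref{lem:family} with $B_{\Kb}\to Y_{\Kb}$ Galois of $p$-power degree, so that $\Gamma\subseteq\pi_1(B)$. After enlarging $K$, the section $s$ takes values in $\pi_1(B)$, and then so does $t$.

The divisor $D$ is a disjoint union of sections of the constant family $C\to B$. So $\Delta_B$ acts unipotently on the mod $p$ cohomology of the fibres of $C\setminus D$. By (S3), it acts through a pro-$p$ group on the $p$-adic $H^1$ of the fibres of $Z_n$. The group $\Gamma$ has no non-trivial pro-$p$ quotient, so it acts trivially. Thus
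\[
V_{\chi,\lambda}(s)\cong V_{\chi,\lambda}(t)
\]
for all $\chi$ and all $p$-adic $\lambda$. The two compatible systems therefore have the same Frobenius polynomials. So the isomorphism holds for every $\lambda$, whenever $\chi$ satisfies the conclusion of Proposition~\ref{prop:irred} for $s$.

Let $u\notin\Sigma$ be a place with $K_u=\Q_\ell$ and $\ell>\ell_0$. Such places have density one, and $\ell\equiv1\pmod e$ because $\mu_e\subset K$. Choose $\lambda$ inducing $u$. The local points of $s$ and $t$ on $B$ give two cyclic data $(C,D,M)$ and $(C,D',M')$ over $\mathsf W$, with
\[
D=\pi^*y_u(s),\qquad D'=\pi^*y_u(t).
\]
For all large $n$, Lemma~\ref{lem:dict}(2) gives a morphism with $\alpha_0\neq0$ at half or more of the points of $J[p^n](k)$. By Lemma~\ref{lem:count}, these points are Zariski dense.

By Proposition~\ref{prop:compare}, the class $(e-2)(h-1)[D'-D]$ has $\ell$-power order in $J(k)$. Applying $\pi_*$ shows that the reduction of $e(e-2)(h-1)[y_u(t)-y_u(s)]$ has $\ell$-power order. Lemma~\ref{lem:torsion} then gives $P\in J_Y(K)$ with $[y_u(t)-y_u(s)]=P$ for every finite $u$. At a place $v\mid p$ we have $y_v(s)=y_v(t)$ by Theorem~\ref{thm:known}(3). Hence $P=0$.
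\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $K_\Sigma(p)$ be the maximal pro-$p$ extension of $K$ unramified outside $\Sigma$. By Burnside's basis theorem, hypothesis (ii) says that $G_v$ surjects onto $\Gal(K_\Sigma(p)/K)$.

Let $s$ and $t$ be Selmer sections with $y_v(s)=y_v(t)$. Let $G_K$ act on the set $\Delta_Y^{(p)}$ by
\[
\sigma\cdot\gamma=t(\sigma)\,\gamma\,s(\sigma)^{-1}.
\]
The kernel of $\Aut\Delta_Y^{(p)}\to\Aut H_1(Y_{\Kb},\F_p)$ is pro-$p$. So by (i), this action factors through a pro-$p$ group. At $u\notin\Sigma$ it is the action on pro-$p$ paths between two integral points of a smooth proper model, so it is unramified. Thus it factors through $\Gal(K_\Sigma(p)/K)$.

Since $y_v(s)=y_v(t)$, the group $G_v$ has a fixed point. This point is then fixed by $G_K$, which means that $s$ and $t$ are conjugate in $\pi_1^{(p)}(Y)$. Theorem~\ref{thm:B} gives injectivity, and Theorem~\ref{thm:A} gives finiteness.
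\end{proof}

\section{Fermat curves}\label{s:fermat}

We determine the image of $\loc_v$ by a descent and then apply Theorem~\ref{thm:C}. The descent increases a $2$-adic valuation until it contradicts a finiteness theorem. This device comes from the work of Freitas, Kraus and Siksek on $S$-unit equations \cite{FKS}.

Let $K$ be as in Theorem~\ref{thm:D}, and let $v$ be its place above $2$. Take $p=2$, and let $\Sigma$ consist of the places above $2\infty$. A quadratic extension which is unramified outside $\Sigma$ and split at $v$ is unramified at all finite places. There is no such extension, so $G_v$ surjects onto $\Gal(K_\Sigma(2)/K)$.

Put $L=K(i)\subset K_\Sigma(2)$. It has a unique place $w$ above $2$, and
\begin{equation}\label{eq:loctype}
G_w\to\Gal(L_\Sigma(2)/L)\quad\text{is surjective.}
\end{equation}
We also write $w$ for the valuation, normalised by $w(2)=1$.

Let $\mathcal S\subset L^\times/L^{\times4}$ be the finite group of classes whose valuations away from $w$ are divisible by $4$. For $a,b\in\mathcal S$, consider the curve and function
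\[
F_{a,b}\colon ax^4+by^4=z^4,\qquad\tau=ax^4/z^4.
\]
Let $\cT\subset\mathbb P^1(L_w)$ be the union of the sets $\tau(F_{a,b}(L_w)^\Sel)$. It is finite by Theorem~\ref{thm:A}. Permuting the coordinates shows that it is stable under $\tau\mapsto1-\tau$ and $\tau\mapsto1/\tau$.

\begin{lem}\label{lem:descent}
If $\tau_0\in\cT$ and $w(\tau_0)>6$, then $\tau_0=0$.
\end{lem}

\begin{proof}
Suppose not, and choose a non-zero $\tau_0\in\cT$ of maximal valuation. It is the value of $\tau$ at the local point $y_w$ of a Selmer section $s$ of some $F_{a,b}$.

As $w(\tau_0)>3$, the binomial series gives a fourth root of $1-\tau_0$ in $L_w$. So $b$ is a fourth power in $L_w$. By \eqref{eq:loctype}, it is a fourth power in $L$, and we may take $b=1$. Multiplying $y$ by a power of $i$, we may assume that $y/z$ takes the binomial value at $y_w$. At this point we then have
\[
w(y/z-1)=w(\tau_0)-2,\qquad w(y/z+1)=1.
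\]

Consider the functions
\[
\tau'=-\frac{(y-z)^2}{(y+z)^2},\qquad1-\tau'=\frac{2(y-iz)(y+iz)}{(y+z)^2}.
\]
Each form $y-i^jz$ vanishes at a single point of $F_{a,1}$, to order $4$. This remains true on the smooth model at any odd place. So the fourth roots of $\tau'$ and $1-\tau'$ define a $\mu_4^2$-torsor over $F_{a,1}$ with good reduction outside $\Sigma$. By (S2), its pullback along $s$ is a pair $(a',b')\in\mathcal S^2$.

The section $s$ lifts to a component of the twisted cover $\tau'=a'U^4$, $1-\tau'=b'V^4$. This cover maps to $F_{a',b'}$ by $(U:V:1)$. By (S1), it follows that $\tau'(y_w)\in\cT$. But
\[
w(\tau'(y_w))=2w(\tau_0)-6>w(\tau_0),
\]
contradicting maximality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $s$ be a Selmer section of $x^n+y^n=z^n$ over $K$. Let $s'$ be its image on $F_{1,1}$ over $L$, under the map raising the coordinates to the power $n/4$.

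Write $y_v(s)$ in primitive coordinates. The residue field of $K_v$ is $\F_2$, so exactly one coordinate is a non-unit. Its valuation is at least $1/[K:\Q]$. Hence one of $\tau$, $1-\tau$ and $1/\tau$ has valuation at least $n/[K:\Q]>6$ at $y_w(s')$. By Lemma~\ref{lem:descent}, the point $y_w(s')$ satisfies $xyz=0$.

Such a point is defined over $L(\mu_8)\subset L_\Sigma(2)$. It is also defined over $L_w$, so by \eqref{eq:loctype} it is $L$-rational. Theorem~\ref{thm:C} applies to $F_{1,1}$ over $L$, by (S3) and \eqref{eq:loctype}. It shows that $s'$ is the section of this rational point.

Therefore $y_u(s)$ lies in the finite subscheme $xyz=0$ for every finite place $u$. Theorem~\ref{thm:known}(2) completes the proof.
\end{proof}

\end{document}
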